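\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\I}{Im}
\DeclareMathOperator{\Ree}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{[\![#1]\!]}

\title[Multi-solitons for the subcritical NLS]{Stability of multi-solitons with arbitrary distinct velocities for the one-dimensional subcritical Schr\"odinger equation}
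\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing pure power Schr\"odinger equation on the line with $2<p<5$. For every $p$ outside a countable set, we prove that all sums of well-separated, receding solitons are orbitally stable in $H^1$ and asymptotically stable near each soliton. The number of solitons, their frequencies and their distinct velocities are arbitrary. The perturbation needs no symmetry or spatial decay, and no spectral hypothesis is left unverified. The main tool is an almost conservation law for the number of radiation quanta, in which the internal mode of each soliton is weighted by the order of its Fermi golden rule.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This article concerns the multi-solitons of
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\partial_x^2u+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R,\qquad 2<p<5 .
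\end{equation}
The equation is globally well-posed in $H^1$ and conserves
\[
M(u)=\frac12\int|u|^2,\qquad P(u)=\frac12\I\int\bar uu_x,\qquad E(u)=\int\frac{|u_x|^2}2-\frac{|u|^{p+1}}{p+1}.
\]
Set
\[
Q(x)=\Big(\frac{p+1}2\sech^2\frac{(p-1)x}2\Big)^{\frac1{p-1}},\qquad
\fg_{\omega,v,y,\theta}f(x)=e^{i\theta+\frac i2v(x-y)}\omega^{\frac1{p-1}}f\big(\sqrt\omega(x-y)\big).
\]
The solitons are the solutions $\fg_{\omega,v,y,\theta}Q$ with $\omega,v$ constant, $\dot y=v$ and $\dot\theta=\omega+v^2/4$. Each is orbitally stable \cite{CL}. Martel and Merle \cite{MM} constructed solutions converging to any sum of solitons with distinct velocities. The soliton resolution picture presupposes that such sums are stable.

In the energy space, the reference result is that of Martel, Merle and Tsai \cite{MMT}. They proved orbital stability under two restrictions. The nonlinearity must be flat at the origin, which excludes every subcritical power on the line. The relative speeds must also be large:
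\begin{equation}\label{MMT}
(v_{j+1}-v_j)^2>4|\omega_{j+1}-\omega_j| .
\end{equation}
For $p=3$, stability is known through complete integrability; see \cite{KT}.

A second approach rests on dispersive estimates for charge transfer models. It gave asymptotic stability for localized perturbations, flat nonlinearities and large relative speeds, under spectral assumptions. See Perelman \cite{P1} for two solitons on the line, and \cite{P2,RSS} for dimensions $d\ge3$. Chen and Moutinho built the one-dimensional linear theory for any number of potentials in \cite{CM1}, which is our starting point, and removed its large velocity assumption in \cite{CM2}. In \cite{CM3} they applied it to powers $p>13/2$, where the solitons are unstable, and obtained scattering on a manifold of finite codimension in a weighted space.

For subcritical powers $p\neq3$, even a single soliton was treated only recently. Building on the virial method of Kowalczyk, Martel and Mu\~noz \cite{KMM} and on Martel's work on cubic-quintic equations \cite{Ma1,Ma2}, Cuccagna and Maeda proved local asymptotic stability for even data and $0<|p-3|\ll1$ \cite{CuM1}. They studied further exponents in \cite{CuM2,CuM3}. To our knowledge, neither orbital nor asymptotic stability of a sum of two solitons was known for any subcritical power $p\ne3$.

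There are two obstacles. First, solitons can be arbitrarily small in $H^1$, so the remainder does not follow a linear flow. Second, if \eqref{MMT} fails, the transfer of mass from one soliton to another can release energy, and the monotonicity formula of \cite{MMT} does not forbid it. One has to know how a soliton absorbs and emits radiation. Since the solitons of \eqref{NLS} with $p\neq3$ have an internal mode, this is a nonlinear question.

We overcome both obstacles for all but countably many $p\in(2,5)$.

\subsection{Organization and notations}
\subsubsection{Organization}
Section \ref{s:spec} contains the linear theory for one potential. The solution is decomposed in Section \ref{s:prof}, and local decay is proved in Section \ref{s:loc}. Section \ref{s:num} establishes the almost conservation law. Theorems \ref{main} and \ref{generic} are proved in Sections \ref{s:proof} and \ref{s:fgr}.

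\subsubsection{Notations}
We write
\[
F(u)=|u|^{p-1}u,\quad X(u)=i(u_{xx}+F(u)),\quad \Lambda=\tfrac1{p-1}+\tfrac x2\partial_x,\quad \beta=\tfrac2{p-1}-\tfrac12>0 .
\]
Thus $\fg_{\omega,v,y,\theta}$ multiplies $M$ by $\omega^\beta$. For scalar functions, $\langle f,g\rangle=\Ree\int f\bar g$ and $\vec f=(f,\bar f)^T$. For $\C^2$-valued functions, $(f,g)=\int f\cdot\bar g$ and $f^\sharp=\sigma_1\bar f$, where $\sigma_1,\sigma_3$ are the Pauli matrices. In particular $\langle if,g\rangle=\frac12(i\sigma_3\vec f,\vec g)$.

The letter $\kappa$ denotes positive decay rates depending on $p$. The class $\cX$ consists of the smooth functions whose derivatives of all orders are $O(e^{-\kappa|x|})$ for some $\kappa$. We fix $\gamma>0$ much smaller than the finitely many rates that occur, and put
\[
\norm f_0=\norm{e^{-\gamma|x|}f}_{L^2},\qquad \norm f_1=\norm f_0+\norm{f_x}_0 .
\]

\subsection{Main results}
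\subsubsection{Admissible exponents}
The linearization $\mathcal L_0=DX(Q)-i$ acts on $\vec f$ as $-i\cH$, where
\[
\cH=\sigma_3(-\partial_x^2+1)-\frac{Q^{p-1}}2\begin{pmatrix}p+1&p-1\\1-p&-p-1\end{pmatrix}.
\]
For $p\ne3$, Proposition \ref{spec} shows that $\cH$ has exactly one positive eigenvalue $\lambda\in(0,1)$. It has a real even eigenfunction $\xi$, the internal mode. Suppose that $1/\lambda\notin\mathbb N$, and define $N\ge2$ by
\[
(N-1)\lambda<1<N\lambda .
\]
Put $W_1=\xi$. Given $W_1,\dots,W_{n-1}$, form the polynomial $(U,V)^T=(Q,Q)^T+\sum_{k<n}z^kW_k$ and set
\begin{equation}\label{rec}
G_n=\text{coefficient of $z^n$ in }(UV)^{\frac{p-1}2}\begin{pmatrix}U\\-V\end{pmatrix},\qquad W_n=(\cH-n\lambda)^{-1}G_n .
\end{equation}
This defines $W_1,\dots,W_{N-1}$ and $G_N$. Let $\psi$ be the real, even, bounded solution of $\cH\psi=N\lambda\psi$, which is unique up to a factor by Lemma \ref{jost}. The Fermi golden rule constant is
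\begin{equation}\label{Gamma}
\Gamma=\int_\R G_N\cdot\sigma_3\psi\,dx .
\end{equation}

\begin{definition}
An exponent $p\in(2,5)$ is \emph{admissible} if $p\ne3$, $1/\lambda\notin\mathbb N$ and $\Gamma\ne0$.
\end{definition}

\begin{theorem}[Fermi golden rule]\label{generic}
The non-admissible exponents form a countable closed subset of $(2,5)$. It has no accumulation point in $(2,3+\sqrt3)$.
\end{theorem}

\subsubsection{Stability and asymptotic stability}
\begin{theorem}[Stability of multi-solitons]\label{main}
Let $p$ be admissible. Let $m\ge1$, $\omega_1^0,\dots,\omega_m^0>0$ and $v_1^0<\dots<v_m^0$. There are $C,c,\delta_0,L_0>0$ with the following property. Suppose that $u$ is an $H^1$ solution of \eqref{NLS} such that, for some $y_j^0,\theta_j^0\in\R$,
\[
\Big\|u(0)-\sum_{j=1}^m\fg_{\omega_j^0,v_j^0,y_j^0,\theta_j^0}Q\Big\|_{H^1}\le\delta\le\delta_0,\qquad y^0_{j+1}-y_j^0\ge L\ge L_0 .
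\]
Put $\eps_0=\delta+e^{-cL}$. Then there are $C^1$ functions $\omega_j,v_j,y_j,\theta_j$ on $[0,\infty)$ such that the following holds with $\fg_j(t)=\fg_{\omega_j(t),v_j(t),y_j(t),\theta_j(t)}$.
\begin{enumerate}
\item[(a)] \emph{(Orbital stability.)} For all $t\ge0$,
\[
\Big\|u(t)-\sum_j\fg_j(t)Q\Big\|_{H^1}+\sum_j\big(|\omega_j-\omega_j^0|+|v_j-v_j^0|+|\dot y_j-v_j^0|\big)\le C\eps_0 ,
\]
and $|\omega_j(t)-\omega_j(0)|+|v_j(t)-v_j(0)|\le C\eps_0^2$.
\item[(b)] \emph{(Asymptotic stability.)} As $t\to+\infty$, $\omega_j(t)$ converges, $v_j(t)$ and $\dot y_j(t)$ converge to a common limit, and
\[
\fg_j(t)^{-1}u(t)\longrightarrow Q\quad\text{uniformly on compact sets.}
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $p$ be admissible. Let $u_*$ be a solution that converges in $H^1$, as $t\to+\infty$, to a sum of $m$ solitons with distinct velocities. If $u(0)$ is close enough to $u_*(0)$ in $H^1$, then (a) and (b) hold for $u$ from some time on. The limiting frequencies and velocities of $u$ tend to those of $u_*$ as $u(0)\to u_*(0)$.
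\end{corollary}
This follows from Theorem \ref{main}, applied at a large time, and continuous dependence. The solitons of $u_*$ may collide before that time.

\begin{remark}
The convergence in (b) cannot be replaced by scattering of the remainder. Indeed, by \cite{MM} the remainder may contain one more soliton of arbitrarily small norm. The exclusion of $p=3$ is also needed for (b), because of breathers close to the soliton (see \cite{CuM1}). We make no claim for $p\le2$ or for the other non-admissible exponents, if Theorem \ref{generic} leaves them undecided only for technical reasons.
\end{remark}

\subsection{Sketch of key ideas}
Write $u=\sum_jU_j+\eta$. Here $U_j$ is a soliton whose internal mode has amplitude $z_j$. Assume on $[0,T]$ that $\eta$ and the $z_j$ have size $\eps$. We improve this bound in three steps.

\subsubsection{Local decay}
We first show that $|z_j|^N$ and the local $H^1$ norm of $\eta$ near each soliton have size $\eps$ in $L^2_t$. This step adapts single-soliton methods: the virial estimate of \cite{KMM}, the refined profiles and cut-off smoothing estimates of \cite{CuM1,CuM2}, and the functional of \cite{KM} for the Fermi golden rule of Sigal \cite{S}. The other solitons are kept inside the virial functional, so no cut-off between solitons is needed.

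\subsubsection{Counting quanta}
The linear flow conserves the positive form $(\sigma_3\operatorname{sgn}(\cH)\vec\eta,\vec\eta)$, which differs from the mass by an exponentially localized term. It counts radiation quanta. The resonant interaction exchanges one such quantum for $N$ quanta of the internal mode. We show that adding the energy of the mode divided by $N\lambda$ cancels this exchange, for absorption as well as emission. The resulting law gives
\[
\norm\eta_{L^2}^2+\sum_j|z_j|^2\lesssim\eps_0^2+\eps^{2+\alpha},\qquad\alpha>0,
\]
and the same bound for the change of each soliton's mass. Thus the mass transfer that leads to \eqref{MMT} is negligible. A related balance of mass, for small bound states of a potential, appears in \cite{GW}.

\subsubsection{One-sided virial estimates}
It remains to control $\eta_x$ and the velocities. As in \cite{MMT}, we use the monotonicity of momentum to the right of a moving point. We place that point on a soliton, and not between two solitons. The errors are then local terms controlled by the first step, and the flatness assumption is not needed.

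\section{Spectral theory for the linearized operator with one potential}\label{s:spec}

We use the following facts of Weinstein \cite{W}; see also \cite[\S2]{CGNT}. The spectrum of $\cH$ is real, and its essential part is $\{|\tau|\ge1\}$. The generalized kernel is spanned by the vectors associated with $iQ,\Lambda Q,Q',ixQ$. Moreover,
\begin{equation}\label{wein}
(\sigma_3\cH f,f)\gtrsim\norm f_{H^1}^2\quad\text{if $\sigma_3f$ is orthogonal to the generalized kernel.}
\end{equation}
Note also that $\cH^*=\sigma_3\cH\sigma_3$ and $(\cH f)^\sharp=-\cH f^\sharp$. With $f_\pm=f_1\pm f_2$, the equation $\cH f=\tau f$ reads
\begin{equation}\label{Lpm}
L_+f_+=\tau f_-,\quad L_-f_-=\tau f_+,\qquad L_+=-\partial_x^2+1-pQ^{p-1},\quad L_-=-\partial_x^2+1-Q^{p-1}.
\end{equation}

\subsection{Eigenvalues and resonances}
Results like part (i) below are in \cite{KS,Kim}. We include the proof because it also constructs $\psi$.

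\begin{lemma}\label{jost}
(i) $\cH$ has no eigenvalue with $|\tau|\ge1$.

(ii) For $\tau>0$ there is a nonzero real even solution of $\cH\psi_\tau=\tau\psi_\tau$ with $\psi_\tau=O(e^{(\Ree\sqrt{1-\tau}+\epsilon)|x|})$ for every $\epsilon>0$. It extends holomorphically in $(p,\tau)$, and the bound is uniform in a small complex neighborhood of each real point. If $\tau>1$, then $\psi_\tau$ is bounded and spans the bounded even solutions.
\end{lemma}
\begin{proof}
Let $k=\sqrt{1+\tau}>1$. A Volterra equation gives a solution $f=e^{-kx}((0,1)^T+O(e^{-x}))$ at $+\infty$, holomorphic in $(p,\tau)$, whose expansion can be differentiated. Both $f_+$ and $-f_-$ are positive for large $x$. Let $x_0\ge0$ be minimal such that this holds on $(x_0,\infty)$. By \eqref{Lpm}, and since $L_-Q=L_+Q'=0$, we have for $x>x_0$
\[
Q^2\Big(\frac{-f_-}Q\Big)'=-\tau\int_x^\infty Qf_+<0,\qquad
Q'^2\Big(\frac{f_+}{|Q'|}\Big)'=\tau\int_x^\infty|Q'|f_-<0 .
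\]
If $x_0>0$, both functions would still be positive at $x_0$. Hence $x_0=0$, and the first identity gives $f_-(0)<0<f_-'(0)$. If $\tau\ge1$, every solution in $L^2(0,\infty)$ is a multiple of $f$. So no even or odd eigenfunction exists, which proves (i).

Let $\psi_\tau$ be the solution with $\psi_\tau(0)=(f_2'(0),-f_1'(0))^T\neq0$ and $\psi_\tau'(0)=0$. The Wronskian $\psi\cdot f'-\psi'\cdot f$ is constant for every solution $\psi$. Among even solutions it vanishes exactly on the multiples of $\psi_\tau$. Its vanishing says that $\psi_2'+k\psi_2=O(e^{-x})(|\psi|+|\psi'|)$. Therefore $(\psi_1,\psi_1',\psi_2)$ solves an exponentially small perturbation of a constant system with exponents $\pm\sqrt{1-\tau}$ and $-k$. Gronwall's inequality gives the bounds. Finally, a bounded solution has zero Wronskian with $f$.
\end{proof}

\begin{proposition}\label{spec}
Let $p\in(2,5)\setminus\{3\}$.
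\begin{enumerate}
\item[(i)] $\cH$ has exactly one eigenvalue $\lambda$ in $(0,1)$. It is algebraically simple and analytic in $p$, its eigenfunction is even, and $\lambda^2\ge1-(p-3)^2/4$.
\item[(ii)] The equations $\cH f=\pm f$ have no nonzero bounded solution.
\item[(iii)] On $(3,5)$, $\lambda$ decreases strictly from $1$ to $0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $q=2/(p-1)\in(\frac12,2)$, $y=x/q$ and $\nu=q^2\tau$. Define
\[
\sd=\partial_y+q\tanh y,\qquad L_j=-\partial_y^2+q^2-(q+1-j)(q+2-j)\sech^2y .
\]
Then $q^2L_+=L_0$, $q^2L_-=L_1=\sd^*\sd$ and $L_2=\sd\sd^*$. We use the mirror identity $\sd L_0\sd^*=\sd^*L_3\sd$ of Chang, Gustafson, Nakanishi and Tsai \cite[\S3]{CGNT}, which can be checked by expansion. It gives
\[
\sd^2L_0L_1=L_2L_3\sd^2,\qquad L_1L_0\sd^{*2}=\sd^{*2}L_3L_2 .
\]
For $\tau>0$, the map $f\mapsto w=\sd^2f_-$ therefore sends solutions of \eqref{Lpm} to solutions of
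\begin{equation}\label{mirror}
L_3w=\nu\tilde w,\qquad L_2\tilde w=\nu w .
\end{equation}
It is injective, because $L_0L_1$ annihilates $\ker\sd^2=\operatorname{span}\{Q,yQ\}$. Conversely, a nonzero $L^2$ solution of \eqref{mirror} gives an eigenfunction with $f_+=\sd^{*2}\tilde w$.

Let $\ell=|q-1|\in(0,1)$. In some order, $L_2$ and $L_3$ are the operators
\[
L_a=-\partial_y^2+q^2-\ell(\ell+1)\sech^2y,\qquad L_r=-\partial_y^2+q^2+\ell(1-\ell)\sech^2y .
\]
The lowest eigenvalue of $L_a$ is $q^2-\ell^2=2q-1>0$, and $L_r\ge q^2$. Label the two components of \eqref{mirror} as $w_a,w_r$ accordingly. Then \eqref{mirror} describes the null space of the form
\[
\mathfrak q_\nu=\int w_a'^2+w_r'^2+\ell\sech^2y\,\big((1-\ell)w_r^2-(1+\ell)w_a^2\big)+(q^2-\nu)(w_a^2+w_r^2)+\nu(w_a-w_r)^2 .
\]
If $w_a(0)=0$, then $2\int\sech^2y\,w_a^2\le\int w_a'^2$, since $\tanh''=-2\sech^2\tanh$. As $\ell(\ell+1)<2$, we obtain
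\begin{equation}\label{codim}
\mathfrak q_\nu>(q^2-\nu)\int(w_a^2+w_r^2)\quad\text{if }w_a(0)=0,\ (w_a,w_r)\ne0,\ 0\le\nu\le q^2 .
\end{equation}
For $\nu=q^2$ the right side is read as zero. In that case the form and \eqref{codim} make sense whenever $w_a',w_r',w_a-w_r\in L^2$, and
\[
\mathfrak q_{q^2}(1,1)=-4\ell^2<0 .
\]

(i) Let $\mathsf m(\nu)$ be the bottom of the spectrum of $\mathfrak q_\nu$ on $L^2$. By \eqref{codim} there is at most one eigenvalue below the essential spectrum $[q^2-\nu,\infty)$. It is simple, and its eigenvector is even and can be taken nonnegative. The function $\mathsf m$ is concave, $\mathsf m(0)>0$, and $\mathsf m(q^2)<0$, as one sees by cutting off $(1,1)$. So $\mathsf m$ has exactly one zero in $(0,q^2)$, and we write it as $q^2\lambda$. There $\partial_\nu\mathsf m=-2\int w_aw_r<0$, so $\lambda$ is analytic. By \eqref{wein}, $(\sigma_3\xi,\xi)>0$, which excludes a Jordan block. Finally, \eqref{mirror} gives $(2q-1)\norm{w_a}\le\nu\norm{w_r}$ and $q^2\norm{w_r}\le\nu\norm{w_a}$. Hence $\lambda^2\ge(2q-1)/q^2=1-(p-3)^2/4$.

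(ii) Consider a nonzero bounded solution of \eqref{mirror} with $\nu=q^2$. Then $w_a'$, $w_r'$ and $w_a-w_r$ decay exponentially, and the solution is a null vector of $\mathfrak q_{q^2}$. Together with $(1,1)$ it spans a plane on which $\mathfrak q_{q^2}\le0$. This contradicts \eqref{codim}.

(iii) Here $\ell=1-q$. At the eigenvalue, $(L_r+\nu)(w_a-w_r)=2\ell\sech^2y\,w_a$, so $w_a\ge w_r\ge0$. The derivative of $\mathsf m(q^2\lambda)$ in $q$, at fixed $\lambda$, is therefore
\[
\int2q(w_a^2+w_r^2-2\lambda w_aw_r)+\sech^2y\,\big((1+2\ell)w_a^2-(1-2\ell)w_r^2\big)>0 .
\]
Thus $\lambda$ increases with $q$. The limit at $p=3$ follows from (i). When $q=\frac12$, $L_a$ has a kernel element $w$, and $\mathfrak q_\nu(w,tw)<0$ for every $\nu>0$ and small $t>0$. Hence $\lambda\to0$ as $p\to5$.
\end{proof}

Suppose that $|\tau|<1$, $w\in L^2$, and $(\cH-\tau)w$ and its derivatives are $O(e^{-\kappa|x|})$ with $\kappa<\sqrt{1-|\tau|}$. Then the free Green function shows that $w$ and its derivatives obey the same bound. By induction in \eqref{rec},
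\begin{equation}\label{Wn}
W_n=O(e^{-(1-n\lambda)|x|}),\qquad G_n=O(e^{-(p-n\lambda)|x|}),
\end{equation}
with all derivatives. Since $N\lambda<2<p$, we have $G_N\in\cX$, and the integral \eqref{Gamma} converges.

\subsection{A uniform resolvent estimate}
Let $P_d$ be the spectral projection for the eigenvalues $0,\pm\lambda$, and let $P_c=1-P_d$.

\begin{lemma}\label{res}
For all $\tau\in\R$ and all compactly supported $w\in H^1(\R,\C^2)$,
\[
\norm w_0\lesssim\norm{(\cH-\tau)w}_{L^1}+\norm{P_dw}_{L^2}.
\]
\end{lemma}
\begin{proof}
Let $f=(\cH-\tau)w$, $k_1^2=1-\tau$ and $k_2^2=1+\tau$, with $\Ree k_j\ge0$. Then $-w_j''+k_j^2w_j=g_j$, where $|g|\lesssim|f|+e^{-(p-1)|x|}|w|$. Since $w$ has compact support,
\begin{equation}\label{volt}
|w_j'+k_jw_j|(x)\le\int_x^\infty|g_j|,\qquad|w_j'-k_jw_j|(x)\le\int_{-\infty}^x|g_j| .
\end{equation}
Hence $|w_j'|+|k_jw_j|\lesssim\norm f_{L^1}+\norm w_0$, which proves the claim for large $|\tau|$.

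Suppose the claim fails for bounded $\tau$. Then there are $\tau_n\to\tau$ and $w^n$ with $\norm{w^n}_0=1$, $f^n\to0$ in $L^1$ and $P_dw^n\to0$. The derivatives of the $w^n$ are uniformly bounded. So a subsequence converges in $\norm\cdot_0$ to some $w\ne0$ with $\cH w=\tau w$, $P_dw=0$ and $|w|\lesssim\langle x\rangle$. Passing to the limit in \eqref{volt} gives $|w_j'\pm k_jw_j|\lesssim e^{-|x|/2}$ for $\pm x>0$. If $k_j$ is imaginary, this holds for both roots. Thus $w_j$ is bounded, and it decays exponentially if $k_j\ne0$. This contradicts Lemma \ref{jost} and Proposition \ref{spec}.
\end{proof}

\subsection{The sign of $\cH$}
By \eqref{wein}, $(\sigma_3\cH f,g)$ is an equivalent scalar product on $H^1\cap\Ran P_c$, and $\cH$ is self-adjoint for it. Let $P_\pm$ be its spectral projections on the two half-lines, extended by zero on $\Ran P_d$. Set
\[
S=P_+-P_-,\qquad K=\sigma_3S-1 .
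\]
Note that $(Sf)^\sharp=-Sf^\sharp$, and that $\sigma_3S$ and $\sigma_3S\cH$ are symmetric.

\begin{lemma}\label{sign}
The operator $K$ is compact on $L^2$, and $e^{\kappa\langle x\rangle}Ke^{\kappa\langle x\rangle}$ is bounded from $L^2$ to $H^1$ for small $\kappa>0$. There is $c_0>0$ such that
\begin{equation}\label{coer}
(\sigma_3Sf,f)\ge c_0\norm f_{L^2}^2-C\norm{P_df}^2_{L^2}.
\end{equation}
The operators $P_\pm$ and $(\cH-\tau)^{-1}P_-$, for $\tau>0$, preserve $\cX$.
\end{lemma}
\begin{proof}
Let $\cH_0=\sigma_3(-\partial_x^2+1)$, and write $\cH P_c+P_d=\cH_0+\mathcal V$. Then $e^{\kappa\langle x\rangle}\mathcal Ve^{\kappa\langle x\rangle}$ is bounded on $L^2$. Let $R(\varsigma)$ and $R_0(\varsigma)$ be the resolvents of $\cH_0+\mathcal V$ and $\cH_0$ at $i\varsigma$, for $\varsigma\in\R$. Both exist and are $O(\langle\varsigma\rangle^{-1})$ on $L^2$.

By its explicit kernel, $R_0(\varsigma)$ obeys the same bound on the spaces $e^{\pm\kappa\langle x\rangle}L^2$, and $\partial_xR_0(\varsigma)$ is $O(\langle\varsigma\rangle^{-1/2})$ on them. Since $\operatorname{sgn}\tau=\frac1\pi\,\mathrm{p.v.}\!\int(\tau-i\varsigma)^{-1}d\varsigma$,
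\[
S+P_d-\sigma_3=\frac1\pi\int_\R(R-R_0)\,d\varsigma=-\frac1\pi\int_\R R_0(\mathcal V-\mathcal VR\mathcal V)R_0\,d\varsigma .
\]
The last integral converges absolutely in the claimed norm. This proves the first sentence of the lemma.

By the spectral theorem, $(\sigma_3Sf,f)=(\sigma_3\cH|\cH|^{-1}P_cf,P_cf)\ge0$. Thus $1+K\ge0$. Its kernel is $\Ran P_d$ because $S^2=P_c$. As $K$ is compact, \eqref{coer} follows.

Finally,
\[
(\cH-\tau)^{-1}P_-=-\frac1{2\pi}\int_\R\frac{R(\varsigma)}{i\varsigma-\tau}\,d\varsigma,
\]
and $R=R_0-R_0\mathcal VR$ is $O(\langle\varsigma\rangle^{-1})$ on $e^{-\kappa\langle x\rangle}L^2$. So the operators in question preserve this space for all small $\kappa$. They commute with the powers of $\cH$, hence they preserve $\cX$.
\end{proof}

\section{Refined profiles and modulation}\label{s:prof}
In Sections \ref{s:prof}--\ref{s:proof}, $p$ is admissible.

\subsection{The profile}
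Define $G=iP_+G_N\in\cX$, and define $r_z$ for $z\in\C$ by
\[
\vec r_z=z^NG+(z^NG)^\sharp .
\]
Both $G^\sharp\in\Ran P_-$ and $(1-P_+)G_N$ belong to $(\cH-N\lambda)\cX$, by Lemma \ref{sign}. So they are orthogonal to $\sigma_3\psi$. Writing $D$ for the real differential in $z$, we get
\begin{equation}\label{r}
(\vec r_z,\sigma_3\psi)=i\Gamma z^N,\qquad D\vec r_z[-i\lambda z]=-iN\lambda S\vec r_z .
\end{equation}
Let $(A_1,\dots,A_4)=(i,\Lambda,\partial_x,ix)$. For a family of functions $\Phi_z$, we put $e_b=A_b\Phi_z$ for $b\le4$, and we let $e_5,e_6$ be its derivatives in $\Ree z$ and $\I z$.

\begin{proposition}\label{profile}
There are $\alpha\in(0,\frac12]$ and even functions $\Phi_z\in\cX$, depending smoothly on small $z\in\C$, such that $\vec\Phi_z=\vec Q+z\xi+(z\xi)^\sharp+O(|z|^2)$, $M(\Phi_z)=M(Q)$, and
\begin{equation}\label{prof}
X(\Phi_z)=\sa(z)\,i\Phi_z+D\Phi_z[\sfc(z)]+R_z,\qquad\langle iR_z,e_b\rangle=0\quad(1\le b\le6).
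\end{equation}
Here $\sa=1+O(|z|)$ is real, $\sfc=-i\lambda z+O(|z|^2)$, and $\sa,\sfc,R$ are $C^1$ in $z$. Moreover,
\begin{equation}\label{R}
|R_z|+|\partial_xR_z|\lesssim|z|^Ne^{-\kappa|x|},\qquad|R_z-r_z|+|z||D(R_z-r_z)|\lesssim|z|^{N+\alpha}e^{-\kappa|x|}.
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1. (Formal expansion.)} We look for a polynomial $\Psi_z$ with
\[
\vec\Psi_z=\vec Q+\sum_{1\le k+l\le N}z^k\bar z^lW_{kl},\qquad W_{lk}=W_{kl}^\sharp,\qquad W_{10}=\xi .
\]
We also look for polynomials $d=\sum_{k\ge1}d_k|z|^{2k}$, with $d_k$ real, and $\tilde{\sfc}=-i\lambda z+\sum_{l\ge1}c_lz|z|^{2l}$. Put
\[
\tilde R=X(\Psi)-i\Psi-d\Lambda\Psi-D\Psi[\tilde{\sfc}] .
\]
For $k\ge l$ and $k+l\geq2$, the coefficient of $z^k\bar z^l$ in the vector form of $\tilde R$ is
\[
-i\big(\cH-(k-l)\lambda\big)W_{kl}+iG_{kl}-\delta_{k,l}\,d_k\overrightarrow{\Lambda Q}-\delta_{k,l+1}\,c_l\xi ,
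\]
where $G_{kl}$ is even and is determined by terms of lower degree.

If $2\le k-l<N$, the operator is invertible. If $k-l$ is $0$ or $1$, its range on even functions has codimension one, with complement $\overrightarrow{\Lambda Q}$ or $\xi$. We then choose $d_k$ or $c_l$ accordingly. In these cases the coefficient can be made zero, and the symmetry under $\sharp$ is preserved.

The terms with $l=0$ obey \eqref{rec}, so $G_{N0}=G_N$. We take $W_{N0}=(\cH-N\lambda)^{-1}(P_-+P_d)G_N$. With these choices, the formal expansion of $\tilde R$ through degree $N$ is $r_z$.

As in \eqref{Wn}, the $W_{kl}$ of degree $n<N$ and their derivatives are $O(e^{-(1-n\lambda)|x|})$. The factor $x$ in $\Lambda$ does no harm, since $d$ has degree at least two. The terms of degree $N$ belong to $\cX$.

\textbf{Step 2. (The remainder.)} Only the term $F(\Psi)$ needs an estimate. Write $\Psi=\Psi_<+\Psi_N$, where $\Psi_N$ is the part of degree $N$. As $F\in C^2$,
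\[
F(\Psi)-F(\Psi_<)-DF(Q)\Psi_N=O(|z|^{N+1}e^{-\kappa|x|}).
\]
This remains true after applying $|z|D$, and the $x$-derivative is $O(|z|^Ne^{-\kappa|x|})$.

Let $\varrho=|z|e^{\lambda|x|}$ and $0<\alpha<\min(\frac12,p-2)$. The terms of degree $n$ in $\Psi_<$ are $O(Q\varrho^n)$. Those in the formal expansion of $F(\Psi_<)$ are $O(Q^p\varrho^n)$. Where $\varrho$ is small, $\Psi_</Q$ is close to $1$, so the Taylor remainder after degree $N$ is $O(Q^p\varrho^{N+1})$. Elsewhere, the Taylor polynomial is $O(Q^p\varrho^N)$ and $F(\Psi_<)=O((Q\varrho^{N-1})^p)$. In both regions the remainder is bounded by a constant times
\[
|z|^{N+\alpha}e^{-(p-(N+\alpha)\lambda)|x|}+|z|^{p(N-1)}e^{-p(1-(N-1)\lambda)|x|}\lesssim|z|^{N+\alpha}e^{-\kappa|x|}.
\]
The operations $\partial_x$ and $|z|D$ preserve the bounds on all monomials, and $|DF(u)|\lesssim|u|^{p-1}$. So the same estimate holds for these derivatives. Thus $\tilde R$ satisfies \eqref{R}.

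\textbf{Step 3. (Normalization.)} Choose $\varpi(z)=1+O(|z|^2)$ so that $\Phi_z=\fg_{\varpi,0,0,0}\Psi_z$ has mass $M(Q)$. This is possible because $\beta\ne0$ and the linear part of $\Psi_z$ is orthogonal to $Q$. By scaling, $X(\Phi_z)$ equals $\varpi\fg_{\varpi,0,0,0}\tilde R$ plus a combination of $e_1,e_2,e_5,e_6$.

The matrix $\langle ie_b,e_{b'}\rangle$ is invertible at $z=0$, since $\langle\Lambda Q,Q\rangle$, $\langle xQ,Q'\rangle$ and $(\sigma_3\xi,\xi)$ are nonzero. We define $R_z$ by subtracting from $\varpi\fg_{\varpi,0,0,0}\tilde R$ the combination of $e_1,e_2,e_5,e_6$ that gives the orthogonality in \eqref{prof}. Since $\vec r_z\in\Ran P_c$, the bounds \eqref{R} are preserved. Finally, pairing the resulting identity with $\Phi_z$ shows that the coefficient of $e_2$ is zero.
\end{proof}

The energy of the internal mode is $h(z)=E(\Phi_z)-E(Q)$. Expanding $E+M$ at its critical point $Q$ gives
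\begin{equation}\label{h}
h(z)=\tfrac\lambda2(\sigma_3\xi,\xi)|z|^2+o(|z|^2)\sim|z|^2 .
\end{equation}

\subsection{The bootstrap setting}
Let $u$ be as in Theorem \ref{main}. We decompose
\[
u=\sum_jU_j+\eta,\qquad U_j=\fg_j\Phi_{z_j},\qquad\zeta_j=\fg_j^{-1}(u-U_j).
\]
The parameters are fixed by the conditions
\begin{equation}\label{orth}
\langle i\zeta_j,e_b(z_j)\rangle=0,\qquad1\le b\le6 .
\end{equation}
Note that $\zeta_j$ contains the other solitons, so it is small only locally. Still, the implicit function theorem applies for each $j$ separately, because the Jacobian is, up to bounded factors, $\langle ie_b,e_{b'}\rangle+O(\norm{\zeta_j}_0)$. It gives $C^1$ parameters as long as $u$ stays close to a sum of distant solitons.

At $t=0$, the quantities $\norm\eta_{H^1}$, $|z_j|$ and the changes in the parameters are $O(\eps_0)$. We write $M_j=M(U_j)=\omega_j^\beta M(Q)$ and $P_j=P(U_j)=\frac12v_jM_j$. We also write $\Delta f=f(t)-f(0)$.

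Let $\eps=B\eps_0$, with $B$ large, and let $v_*=\min_j(v_{j+1}^0-v_j^0)$. We assume that on $[0,T]$
\begin{equation}\label{BS}
\norm\eta_{H^1}^2+\sum_j\big(|z_j|^2+|\Delta\omega_j|+|\Delta v_j|\big)\le\eps^2,\qquad y_{j+1}-y_j\ge\tfrac12(L+v_*t).
\end{equation}

The argument uses a large length $A$, which takes two values, one in Section \ref{s:loc} and one in Section \ref{s:proof}. These values and $B$ are chosen first, then $c$, and finally $\delta_0$ and $L_0$. Thus $\eps$ is as small as we wish in terms of $A$. Implicit constants do not depend on $A,B,T$ unless this is displayed.

The symbol $\fe$ denotes any interaction term of size $O_A(e^{-\kappa_A(L+t)})$, with $\kappa_A>0$. Taking $4c\le\kappa_A$, we have
\[
\sup_t|\fe|+\int_0^T|\fe|\,dt\le\eps^3 .
\]
In particular $\eta$ satisfies the conditions corresponding to \eqref{orth} up to $\fe$.

We now fix $j$ and drop it from the notation. By \eqref{BS},
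\begin{equation}\label{small}
\norm\zeta_{H^1}\lesssim1,\qquad\norm\zeta_1+\norm{e^{-\gamma|x|}\zeta}_{L^\infty}+\norm\zeta_{L^\infty(|x|\le2A)}\lesssim\eps .
\end{equation}
The quantity to be integrated in time is
\[
\cD=\norm\zeta_1^2+|z|^{2N}.
\]

\subsection{Modulation equations}
Introduce the time $s$ by $ds=\omega\,dt$, and set
\[
\mu_1=\frac{\dot\theta-\frac12v\dot y+\frac14v^2}\omega-\sa(z),\quad\mu_2=\frac{\dot\omega}{\omega^2},\quad\mu_3=\frac{v-\dot y}{\sqrt\omega},\quad\mu_4=\frac{\dot v}{2\omega^{3/2}},\quad\mu_5+i\mu_6=z_s-\sfc(z).
\]
Let $\mathcal L_z=DX(\Phi_z)-i\sa(z)$. From \eqref{NLS} and \eqref{prof},
\begin{equation}\label{zeta}
\zeta_s=\mathcal L_z\zeta+R_z-\sum_{b\le6}\mu_be_b-\sum_{b\le4}\mu_bA_b\zeta+O(|\zeta|^2).
\end{equation}
In the original variables, the same equation reads
\begin{equation}\label{lab}
\partial_t(u-U)=X(u-U)+\omega\fg\mathcal F,\qquad\mathcal F=i\big(F(\Phi+\zeta)-F(\Phi)-F(\zeta)\big)+R_z-\sum_{b\le6}\mu_be_b .
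\end{equation}

\begin{lemma}\label{mod}
On $[0,T]$,
\[
|\mu|\lesssim\eps\norm\zeta_0,\qquad|\dot\omega|+|\dot v|\lesssim(|z|^N+\norm\zeta_0)\norm\zeta_0,
\]
and
\begin{equation}\label{hs}
\frac d{ds}h(z)=-\frac{N\lambda}2(\sigma_3S\vec r_z,\vec\zeta)+O(\eps^\alpha\cD).
\end{equation}
\end{lemma}
\begin{proof}
The symmetries of the equation give $DX(\Phi)e_b=A_bX(\Phi)$ for $b=1,3$, and
\[
DX(\Phi)e_2=(\Lambda+1)X(\Phi),\qquad DX(\Phi)e_4=ixX(\Phi)-2e_3 .
\]
Combine these with \eqref{prof} and with its derivative in $z$. Modulo the span of $e_1,\dots,e_6$, we obtain
\[
\mathcal L_ze_b=De_b[\sfc]+R^b,\qquad(R^1,\dots,R^6)=(iR,\ \Lambda R+R,\ R_x,\ ixR,\ \partial_{\Ree z}R,\ \partial_{\I z}R).
\]
Now differentiate \eqref{orth}. The operator $i\mathcal L_z$ is symmetric, so the terms $\langle i\zeta,De_b[\sfc]\rangle$ cancel, and
\begin{equation}\label{sys}
\sum_{b'}\mu_{b'}\langle ie_{b'},e_b\rangle=-\langle i\zeta,R^b\rangle+O(\norm\zeta_0^2+|\mu|\norm\zeta_0).
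\end{equation}
Since $R^b=O(|z|^{N-1}e^{-\kappa|x|})$ and $N\ge2$, the bound on $\mu$ follows.

By parity, and because $M(\Phi_z)$ is constant, the row $b=1$ contains only $\mu_2$ and the row $b=3$ contains only $\mu_4$. In these rows $R^b=O(|z|^Ne^{-\kappa|x|})$. This gives the second bound.

Next, $E'=iX$. By \eqref{prof} and the constancy of the mass,
\[
\frac d{ds}h(z)=\langle iX(\Phi),D\Phi[z_s]\rangle=-\big\langle i(\mu_5e_5+\mu_6e_6),D\Phi[\sfc]\big\rangle .
\]
Combine the rows $b=5,6$ of \eqref{sys} with coefficients $\Ree\sfc$ and $\I\sfc$. The terms in $\mu_1,\mu_3,\mu_4$ vanish, and the term in $\mu_2$ is $O(\eps\cD)$. Hence
\[
\frac d{ds}h(z)=\langle i\zeta,DR[\sfc]\rangle+O(\eps\cD).
\]
By \eqref{R} we may replace $DR[\sfc]$ by $Dr[-i\lambda z]$, with an error $O(\eps^\alpha\cD)$. Then \eqref{r} gives \eqref{hs}.
\end{proof}

\section{Local decay estimates}\label{s:loc}
The goal of this section is the following bound.

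\begin{proposition}\label{decay}
Under \eqref{BS}, $\int_0^T\cD\,dt\lesssim\eps^2$ for each $j$.
\end{proposition}

\subsection{One-sided virial estimates}
Let $n(x)\ge0$ be smooth and even, with $n(x)=|x|$ for $|x|\ge1$. Let $0\le\vartheta\le1$ be smooth, with $\vartheta(x)+\vartheta(-x)=1$ and $\vartheta=1$ on $[1,\infty)$. Set
\[
\rho=e^{-n(x)/A},\qquad\varphi_+(x)=\int_{-\infty}^x\vartheta\rho^2,\qquad\varphi_-(x)=-\varphi_+(-x),\qquad\varphi_\infty=\varphi_+(+\infty)\sim A .
\]
Note that $|\varphi_\pm|\lesssim\langle x\rangle$ uniformly in $A$. Let
\[
g(t,x)=e^{-i\theta-\frac i2vx}(u-U)(t,x+y)=\omega^{\frac1{p-1}}\zeta(t,\sqrt\omega\,x).
\]
Let $\sum^\pm$ denote the sum over the indices $k$ with $\pm(k-j)>0$. Define
\[
Z_\pm=\frac12\I\int\varphi_\pm\bar gg_x\pm\frac12\varphi_\infty v\sum\nolimits^\pm M_k(0).
\]
Near each of the other solitons, $\varphi_\pm$ is constant up to $\fe$. The terms linear in $\eta$ are $\fe$ by \eqref{orth}. Therefore
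\begin{equation}\label{Z}
Z_\pm=\pm\varphi_\infty\sum\nolimits^\pm\Big(P_k-\frac v2\Delta M_k\Big)+O\big(A\norm\eta_{L^2}\norm\eta_{H^1}\big)+\fe .
\end{equation}
In particular $|\Delta Z_\pm|\lesssim A\eps^2$.

\begin{lemma}\label{virial}
For all large $A$, with $C$ independent of $A$,
\[
\dot Z_\pm\ge\frac12\int\vartheta(\pm x)|(\rho g)_x|^2-C\big(\norm\zeta_0+|z|^N+\eps\norm\zeta_1\big)\norm\zeta_1+\fe .
\]
\end{lemma}
\begin{proof}
We treat $\varphi=\varphi_+$; the other case is symmetric. By \eqref{lab},
\[
g_t=X(g)+(\dot y-v)g_x-\tfrac i2\dot vxg+i\,(\text{real function of $t$})\,g+\tilde{\mathcal F},
\]
where $\tilde{\mathcal F}$ is a rescaling of $\mathcal F$. The virial identity, justified in $H^1$ by the usual regularization, gives
\begin{align*}
\frac d{dt}\frac12\I\int\varphi\bar gg_x={}&\int\Big(\varphi'|g_x|^2-\frac{\varphi'''}4|g|^2\Big)-\frac{p-1}{2(p+1)}\int\varphi'|g|^{p+1}\\
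&-\frac{\dot y-v}2\I\int\varphi'\bar gg_x-\frac{\dot v}4\int\varphi|g|^2+O\Big(\int|\tilde{\mathcal F}|\langle x\rangle(|g|+|g_x|)\Big).
\end{align*}
Let $w=\rho g$. Since $(\log\rho)''=0$ for $x\ge1$, integration by parts shows that the first integral equals $\int\vartheta|w_x|^2+O(\norm\zeta_0^2)$.

For the nonlinear term we use an inequality of \cite{KMM}. Let $f\in H^1$ and $J=\int_1^\infty\rho^2|f|^{p+1}=\int_1^\infty e^{(p-1)x/A}|\rho f|^{p+1}$. Integrate by parts and drop the nonpositive boundary term at $x=1$. This gives $J\lesssim A\norm f_{L^\infty}^{(p-1)/2}J^{1/2}\norm{(\rho f)_x}_{L^2(1,\infty)}$, that is,
\[
J\lesssim A^2\norm f_{L^\infty}^{p-1}\int_1^\infty|(\rho f)_x|^2 .
\]
We apply this to the part of $g$ that comes from $\eta$. The part that comes from the other solitons, multiplied by $\rho$, is $\fe$ in $H^1$. Thus
\[
\int\varphi'|g|^{p+1}\lesssim A^2\eps^{p-1}\int\vartheta|w_x|^2+\norm\zeta_0^2+|\fe| .
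\]

Next, $\varphi'\I\bar gg_x=\vartheta\I\bar ww_x$ and $\norm w_{L^2}\lesssim\eps$. By Lemma \ref{mod}, the term containing $\dot y-v$ is $O(\eps^2\norm\zeta_0\norm{\vartheta^{1/2}w_x}_{L^2})$.

As in \eqref{Z}, we have $\int\varphi|g|^2=2\varphi_\infty\sum^+M_k(0)+O(A\eps^2)$. So the term containing $\dot v$ cancels the derivative of the second part of $Z_+$, up to $O(A\eps^2|\dot v|)$. This error is controlled by Lemma \ref{mod}.

Finally, $|\mathcal F|\lesssim e^{-\kappa|x|}(|\zeta|+|z|^N+|\mu|)$. So the last term is $O((\norm\zeta_0+|z|^N)\norm\zeta_1)$. The lemma follows for $\eps$ small in terms of $A$.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
Put $Y=\norm{(\rho g)_x}_{L^2}+\norm\zeta_0$, and write $\tn\cdot$ for the $L^2$ norm in time. Since $|\rho g|(x)\lesssim\langle x\rangle^{1/2}Y$, we have, uniformly in large $A$,
\begin{equation}\label{Y}
\norm\zeta_1+\norm{\zeta_x}_{L^2(|x|\le2A)}+A^{-1}\norm\zeta_{L^2(|x|\le2A)}+A\norm{e^{-\gamma|x|}\zeta}_{L^2(|x|\ge A)}\lesssim Y .
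\end{equation}

\textbf{Step 1. (Virial estimate.)} Add the two inequalities of Lemma \ref{virial} and integrate. Using $|\Delta Z_\pm|\lesssim A\eps^2$, we get
\begin{equation}\label{e1}
\tn Y\lesssim A^{1/2}\eps+\tn{\norm\zeta_0}+\tn{z^N}.
\end{equation}

\textbf{Step 2. (Smoothing estimate.)} Let $\chi_A=\chi(x/A)$, where $\chi$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $w=\chi_A\zeta$. By \eqref{zeta}, \eqref{small} and Lemma \ref{mod},
\[
w_s=\mathcal L_0w+r_z+f,\qquad f=-i(2\chi_A'\zeta_x+\chi_A''\zeta)+(\chi_AR_z-r_z)+\tilde f,
\]
where $\tilde f$ is supported in $|x|\le2A$ and $\norm{\tilde f}_{L^2}\le C_A\eps Y$. Consider the Hilbert norm
\[
\norm f_*^2=\int\frac{|f|^2}{A^{-1}\mathbf 1_{|x|\le2A}+\langle x\rangle^{-2}}\,dx .
\]
It controls the $L^1$ norm uniformly in $A$. By \eqref{Y} and \eqref{R},
\begin{equation}\label{f}
\norm f_*\lesssim A^{-1/2}(Y+|z|^N),\qquad\norm{r_z}_*\lesssim|z|^N .
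\end{equation}
Also, \eqref{orth} gives $\norm{P_d\vec w}_{L^2}\lesssim(\eps+e^{-\gamma A})\norm\zeta_0$.

Multiply $w$ by a cut-off in $s$ that vanishes at both ends of the time interval and equals $1$ at distance at least one from them. This creates an additional source whose norm in $L^2_s$, with values in $\norm\cdot_*$, is at most $C_A\eps$. Now take the Fourier transform in $s$. At each frequency the result has compact support in $x$, so Lemma \ref{res} applies. Plancherel's theorem and \eqref{Y} give
\begin{equation}\label{e2}
\tn{\norm\zeta_0}\lesssim C_A\eps+\tn{z^N}+A^{-1/2}\tn Y .
\end{equation}

\textbf{Step 3. (Damping of the internal mode.)} Let $J=\bar z^N(\vec w,\sigma_3\psi)$, so that $|J|\le C_A\eps^3$. We have $\cH^*\sigma_3\psi=N\lambda\sigma_3\psi$ and $z_s=-i\lambda z+O(|z|^2+\eps Y)$. The leading oscillations therefore cancel in $J_s$. By \eqref{r} and \eqref{f},
\[
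J_s=i\Gamma|z|^{2N}+O\Big(\big(A^{-1/2}|z|^N+C_A\eps Y\big)(Y+|z|^N)\Big).
\]
Since $\Gamma\ne0$, integration gives, for large $A$,
\begin{equation}\label{e3}
\tn{z^N}\lesssim C_A\eps+A^{-1/2}\tn Y .
\end{equation}

Insert \eqref{e2} and \eqref{e3} in \eqref{e1}, and fix $A$ so large that $A^{-1/2}\tn Y$ is absorbed. We obtain $\tn Y+\tn{z^N}\lesssim\eps$. By \eqref{Y}, the proposition follows. \qed

\section{Almost conservation of the number of quanta}\label{s:num}
For each soliton, define
\[
\mathcal J=M(U)-\omega^\beta\mathcal B,\qquad\mathcal B=\frac14(K\vec\zeta,\vec\zeta)+\frac{h(z)}{N\lambda}.
\]

\begin{proposition}\label{number}
Under \eqref{BS}, $|\dot{\mathcal J}|\lesssim\eps^\alpha\cD$.
\end{proposition}
\begin{proof}
By \eqref{orth}, $M(u)=M(U)+M(u-U)$. So conservation of mass and \eqref{lab} give
\[
\frac d{ds}M(U)=-\omega^\beta\langle\zeta,\mathcal F\rangle .
\]
The expression $F(\Phi+\zeta)-F(\Phi)-F(\zeta)-DF(Q)\zeta$ is bounded both by $Ce^{-\kappa|x|}|\zeta|$ and by $C(|z|+|\zeta|)|\zeta|$. Taking the geometric mean and using \eqref{small}, we bound it by $C\eps^{1/2}e^{-2\gamma|x|}|\zeta|$. With \eqref{R} and Lemma \ref{mod}, this yields
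\begin{equation}\label{n1}
\langle\zeta,\mathcal F\rangle=\langle\zeta,iDF(Q)\zeta\rangle+\tfrac12(\vec r_z,\vec\zeta)+O(\eps^\alpha\cD).
\end{equation}

By Lemma \ref{sign}, $K\vec\zeta$ lies in $H^1$ with an exponential weight, so it can be paired with \eqref{zeta}. Since $K$ is exponentially localized on both sides,
\begin{equation}\label{n2}
\frac d{ds}\frac14(K\vec\zeta,\vec\zeta)=\frac12\Ree(-iK\cH\vec\zeta,\vec\zeta)+\frac12(K\vec r_z,\vec\zeta)+O(\eps^\alpha\cD).
\end{equation}

For smooth compactly supported $\zeta$, the first terms on the right of \eqref{n1} and \eqref{n2} add up to $\frac12\Ree(-i\sigma_3S\cH\vec\zeta,\vec\zeta)$. This is zero because $\sigma_3S\cH$ is symmetric. By density, they cancel for every $\zeta\in H^1$.

The second terms add up to $\frac12(\sigma_3S\vec r_z,\vec\zeta)$. By \eqref{hs}, this is cancelled by $\frac d{ds}h(z)/(N\lambda)$. Hence $\langle\zeta,\mathcal F\rangle+\mathcal B_s=O(\eps^\alpha\cD)$. The remaining term in $\dot{\mathcal J}$ is $O(|\dot\omega||\mathcal B|)=O(\eps^2\cD)$.
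\end{proof}

\begin{corollary}\label{L2}
Under \eqref{BS},
\[
\norm\eta_{L^2}^2+\sum_j\big(|z_j|^2+|\Delta M_j|\big)\lesssim\Xi:=\eps_0^2+\eps^{2+\alpha}.
\]
\end{corollary}
\begin{proof}
Propositions \ref{decay} and \ref{number} give $|\Delta\mathcal J_j|\lesssim\eps^{2+\alpha}$. Since $M(u)=\sum_jM_j+M(\eta)+\fe$, the quantity
\[
\mathcal N=M(\eta)+\sum_j\omega_j^\beta\mathcal B_j=M(u)-\sum_j\mathcal J_j+\fe
\]
satisfies $\mathcal N(t)\le\mathcal N(0)+C\eps^{2+\alpha}\lesssim\Xi$.

Split $\R$ at the midpoints between consecutive $y_j$ into intervals $I_j\ni y_j$, and put $f_j=\fg_j^{-1}(\mathbf 1_{I_j}\eta)$. Then $\norm{\zeta_j-f_j}_0=\fe$. By \eqref{orth}, $\norm{P_d\vec f_j}_{L^2}\lesssim\eps^2$. Hence \eqref{coer} and \eqref{h} give
\[
\mathcal N=\sum_j\omega_j^\beta\Big(\frac14(\sigma_3S\vec f_j,\vec f_j)+\frac{h(z_j)}{N\lambda}\Big)+\fe\ge\frac1C\Big(\norm\eta_{L^2}^2+\sum_j|z_j|^2\Big)-C\eps^3 .
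\]
This bounds $\eta$ and the $z_j$. It follows that $|\mathcal B_j|\lesssim\Xi$, and so $|\Delta M_j|\le|\Delta\mathcal J_j|+C\Xi\lesssim\Xi$.
\end{proof}

\section{Proof of stability and asymptotic stability}\label{s:proof}
\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. (Momentum.)} Let $\Pi_j=\sum_{k>j}P_k$ for $0\le j<m$. Conservation of momentum, \eqref{orth} and Corollary \ref{L2} give
\begin{equation}\label{p0}
|\Delta\Pi_0|\lesssim\eps\,\Xi^{1/2}.
\end{equation}
We now use Lemma \ref{virial} with a second, larger value of $A$. By Proposition \ref{decay}, $\Delta Z_+\ge-C\eps^2$, with $C$ independent of this $A$. Divide by $\varphi_\infty\sim A$, and use \eqref{Z} and Corollary \ref{L2}. We find
\begin{equation}\label{pj}
\Delta\Pi_j\ge-C\big(A^{-1}\eps^2+\eps\,\Xi^{1/2}\big),\qquad1\le j<m .
\end{equation}

\textbf{Step 2. (Energy.)} By \eqref{prof}, $E'(U_k)=iX(U_k)$ is $i\fg_k$ applied to $\omega_kR_{z_k}$ plus a combination of the $e_b$. So \eqref{orth} gives $\langle E'(U_k),\eta\rangle=O(\eps^3)$. Since $\Phi_z$ is even,
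\[
E(U_k)=\omega_k^{\beta+1}\big(E(Q)+h(z_k)\big)+P_k^2/M_k .
\]
Therefore
\[
E(u)=\sum_k\Big(\omega_k^{\beta+1}E(Q)+\frac{P_k^2}{M_k}\Big)+\frac12\norm{\eta_x}_{L^2}^2+O\Big(\norm\eta_{L^2}^2+\sum_k|z_k|^2+\eps^3\Big).
\]
Moreover $\Delta(P_k^2/M_k)=v_k(0)\Delta P_k+O(|\Delta M_k|+\eps^4)$. Conservation of energy, Corollary \ref{L2} and summation by parts yield
\[
\frac12\norm{\eta_x}_{L^2}^2+v_1(0)\Delta\Pi_0+\sum_{j=1}^{m-1}\big(v_{j+1}(0)-v_j(0)\big)\Delta\Pi_j\le C\Xi .
\]
The velocity differences are positive and bounded below. With \eqref{p0} and \eqref{pj}, this gives
\[
\norm{\eta_x}_{L^2}^2+\sum_j|\Delta\Pi_j|\lesssim A^{-1}\eps^2+\eps\,\Xi^{1/2}.
\]

\textbf{Step 3. (Closing the bootstrap.)} The changes of $\omega_k$ and $v_k$ are controlled by those of $M_k$ and $P_k$. So we have proved
\[
\norm\eta_{H^1}^2+\sum_j\big(|z_j|^2+|\Delta\omega_j|+|\Delta v_j|\big)\le C\big(A^{-1}+B^{-1}+\eps^{\alpha/2}\big)\eps^2,
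\]
with $C$ independent of $A$ and $B$. Choose $A$ and $B$ large, and then $\eps$ small. The right side is then at most $\eps^2/2$.

By Lemma \ref{mod}, $\dot y_j=v_j^0+O(\eps)$, which strictly improves the second inequality in \eqref{BS}. By continuity, \eqref{BS} holds for all $t\ge0$. Since $\norm{\Phi_z-Q}_{H^1}\lesssim|z|$, this proves (a).

\textbf{Step 4. (Convergence.)} Proposition \ref{decay} now gives $\int_0^\infty\cD\,dt<\infty$. By Lemma \ref{mod}, $\dot\omega_j$ and $\dot v_j$ are integrable, so $\omega_j$ and $v_j$ converge.

The functions $|z|^{2N}$ and $\norm{e^{-\gamma\langle x\rangle}\zeta}_{L^2}^2$ are integrable in time. By \eqref{zeta} and \eqref{small} they have bounded derivatives, so they tend to zero. Hence $\mu\to0$, and in particular $\dot y_j-v_j\to0$. As $\zeta$ is bounded in $H^1$, it tends to zero uniformly on compact sets. Since $\fg_j^{-1}u=\Phi_{z_j}+\zeta_j$, (b) follows.
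\end{proof}

\section{Proof of the Fermi golden rule}\label{s:fgr}
By Proposition \ref{spec}, there are exponents
\[
3+\sqrt3\le p_2<p_3<\cdots\to5,\qquad\lambda(p_N)=1/N .
\]
Put $p_1=2$. The order of resonance equals $N$ on $(p_{N-1},p_N)\setminus\{3\}$.

Fix $N\ge2$. Formulas \eqref{rec} and \eqref{Gamma}, with $\psi=\psi_{N\lambda}$ from Lemma \ref{jost}, make sense on the larger set $(p_{N-1},5)\setminus\{3\}$. They define a function $\Gamma_N(p)$, whose zeros do not depend on the normalization of $\xi$. Analytic continuation in $p$ was suggested in \cite{CuM1} for $N=2$, starting from $p=3$. We continue $\Gamma_N$ through the threshold $N\lambda=1$ and evaluate it near $p=5$, for every $N$.

\begin{lemma}\label{analytic}
With a suitable local normalization of $\xi$, the function $\Gamma_N$ is analytic near each point of $(p_{N-1},5)$, including $p=3$ when $N=2$.
\end{lemma}
\begin{proof}
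Let $p\ne3$. The eigenvalue $\lambda$ is simple and isolated, and $n\lambda$ lies in the resolvent set for $2\le n<N$. By analytic perturbation theory in the weighted spaces of \eqref{Wn}, $\lambda$ and $W_1,\dots,W_{N-1}$ extend holomorphically in $p$. The bounds \eqref{Wn} hold uniformly, up to an arbitrarily small loss in the exponents. We have $p-N\lambda-\Ree\sqrt{1-N\lambda}>p-2>0$. By Lemma \ref{jost}, the integral \eqref{Gamma} converges uniformly, so it is holomorphic.

Near $p=3$ we continue the internal mode through the threshold (compare \cite{CG}). In \eqref{mirror}, put $u=(w+\tilde w,w-\tilde w)$ and $k=\sqrt{q^2-\nu}$. By Proposition \ref{spec}(i), $k\to0$ as $q\to1$. The system becomes
\[
u_1=n_0+\frac{e^{-k|\cdot|}-1}{2k}*(\mathcal Vu)_1,\qquad u_2=(-\partial_y^2+2q^2-k^2)^{-1}(\mathcal Vu)_2,\qquad2kn_0=\int(\mathcal Vu)_1 .
\]
Here $n_0$ is a constant, and $\mathcal V$ is $(q-1)\sech^2y$ times a matrix polynomial in $q$.

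Fix a small $\epsilon>0$. For $(k,q)$ near $(0,1)$ in $\C^2$, the first two equations define a contraction in $e^{\epsilon|y|}L^\infty$. So $n_0\ne0$ for the eigenfunction, and we normalize $n_0=1$. Then $u$ is holomorphic in $(k,q)$. The implicit function theorem, applied to the third equation, shows that $k$ is holomorphic in $q$.

Thus $\lambda$ and $\xi$ extend holomorphically across $p=3$, with $\xi=O(e^{2\epsilon|x|})$. Since $G_2$ is $Q^{p-2}$ times a quadratic form in $\xi$, the integral \eqref{Gamma} again converges uniformly.
\end{proof}

\begin{lemma}\label{five}
For each $N\ge2$, we have $\Gamma_N(p)\ne0$ for all $p<5$ close enough to $5$.
\end{lemma}
\begin{proof}
We may assume that $\lambda<1/(2N)$. Then \eqref{rec} also defines $W_N$. Let $(U,V)^T=(Q,Q)^T+\sum_{n\le N}z^nW_n$. We compute modulo $z^{N+1}$, and write $[f]_n$ or $f_n$ for the coefficient of $z^n$. By \eqref{rec},
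\begin{equation}\label{UV}
\lambda z\partial_zU+U''-U+(UV)^{\frac{p-1}2}U=0,\qquad-\lambda z\partial_zV+V''-V+(UV)^{\frac{p-1}2}V=0 .
\end{equation}

\textbf{Step 1. (Reduction to a tail coefficient.)} Let $k=\sqrt{1-N\lambda}$. The free Green function gives, as $x\to+\infty$,
\[
U_N=(a_0+o(1))e^{-kx},\qquad V_N=O(e^{-x}),\qquad a_0=\frac1{2k}\int\cosh(kx)\,[(UV)^{\frac{p-1}2}U]_N\,dx .
\]
On the other hand $\psi=((b_0,0)^T+o(1))e^{kx}$. Here $b_0\ne0$, because $N\lambda$ is not an eigenvalue. These expansions can be differentiated. Integrating by parts in $\Gamma_N=\int\sigma_3(\cH-N\lambda)W_N\cdot\psi$, we get $\Gamma_N=4ka_0b_0$. So it suffices to show that $a_0\ne0$.

\textbf{Step 2. (Amplitude and phase.)} Write $U=\varrho e^\Theta$ and $V=\varrho e^{-\Theta}$, with $\varrho_0=Q$ and $\Theta_0=0$. Then \eqref{UV} becomes
\begin{equation}\label{hydro}
\lambda\varrho\,z\partial_z\Theta+\varrho''+\varrho\Theta'^2-\varrho+\varrho^p=0,\qquad\lambda z\partial_z(\varrho^2)+2(\varrho^2\Theta')'=0 .
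\end{equation}
The series $e^{it}U(ze^{-i\lambda t})$ and $e^{-it}V(ze^{-i\lambda t})$ solve the equations for $u$ and $\bar u$, regarded as independent unknowns. So they satisfy the conservation of energy and the variance identity
\[
\frac{d^2}{dt^2}\int x^2u\bar u=16E+\frac{4(5-p)}{p+1}\int(u\bar u)^{\frac{p+1}2}.
\]
All coefficients are integrable by \eqref{Wn}. The conserved energy has no term in $z^n$ for $n\ge1$. Hence
\begin{equation}\label{var}
-n^2\lambda^2\int x^2[\varrho^2]_n=\frac{4(5-p)}{p+1}\int[\varrho^{p+1}]_n,\qquad1\le n\le N .
\end{equation}

\textbf{Step 3. (Uniform bounds as $p\to5$.)} Let $O_n(\cdot)$ denote a bound with an extra factor $e^{n|x|/(2N)}$, uniform in $p$. Set
\[
t_n=-n\lambda\Theta_n(0),\qquad b_n=\sup_xe^{-n|x|/(2N)}|\varrho_n/Q| .
\]
The $b_n$ are finite by \eqref{Wn}. We prove by induction that, once $\xi$ is normalized by $t_1=1$,
\begin{equation}\label{ind}
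|t_n|+b_n\lesssim1,\qquad\Theta_n'=O_n(\lambda).
\end{equation}
Let $\iota_1=0$, and $\iota_n=1$ for $n\ge2$. This factor marks the terms coming from lower orders.

Integrating the second equation in \eqref{hydro} from $x$ to $+\infty$ gives $\Theta_n'=O_n(\lambda(b_n+\iota_n))$. The first equation then reads
\[
L_+\varrho_n=-t_nQ+Q\,O_n(\lambda^2b_n+\iota_n).
\]
Now $L_+\Lambda Q=-Q$. Also, $L_+^{-1}$ is bounded on even functions of size $e^{-(1-n/(2N))|x|}$, uniformly for $p$ near $5$. Therefore, for small $\lambda$,
\[
b_n\lesssim|t_n|+\iota_n,\qquad\varrho_n=t_n\Lambda Q+Q\,O_n(\lambda^2|t_n|+\iota_n).
\]
In particular $t_1\ne0$, because $\xi\ne0$. Insert this expansion in \eqref{var}, and put
\[
c_1=(1-\beta)\int x^2Q^2,\qquad c_2=\frac{4(1+\beta)}{p+1}\int Q^{p+1}.
\]
These constants have positive limits as $p\to5$. We obtain
\[
n^2\lambda^2\big(c_1t_n+O(\lambda^2|t_n|+\iota_n)\big)=(5-p)\big(c_2t_n+O(\lambda^2|t_n|+\iota_n)\big).
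\]
For $n=1$ this says that $(5-p)c_2=\lambda^2c_1(1+O(\lambda^2))$. For $n\ge2$ it then gives $(n^2-1)t_n=O(1+\lambda^2|t_n|)$. This proves \eqref{ind}.

\textbf{Step 4. (Conclusion.)} By \eqref{ind}, $\Theta_1=-\lambda^{-1}+O_1(\lambda)$, $\Theta_n=O_n(\lambda^{-1})$ and $\varrho_n/Q=O_n(1)$. The only term of $[\varrho^pe^\Theta]_N$ with $N$ factors of $\Theta$ is $Q^p\Theta_1^N/N!$. So
\[
[(UV)^{\frac{p-1}2}U]_N=[\varrho^pe^\Theta]_N=Q^p\Big(\frac{(-\lambda)^{-N}}{N!}+O_N(\lambda^{1-N})\Big).
\]
Since $\int\cosh(kx)Q^p$ has a positive limit as $p\to5$, we conclude that $a_0\ne0$ for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
By Lemmas \ref{analytic} and \ref{five}, the zeros of $\Gamma_N$ are isolated in $(p_{N-1},5)$. The non-admissible exponents are $3$, the $p_N$ with $N\ge2$, and the zeros of $\Gamma_N$ in $(p_{N-1},p_N)$. This set is countable. Inside $(2,5)$ it can accumulate only at the points $p_N\ge3+\sqrt3$, which belong to it.
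\end{proof}

\begin{thebibliography}{99}
\bibitem{CL} T. Cazenave and P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 85 (1982).
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007/08).
\bibitem{CM1} G. Chen and A. Moutinho, Dispersive analysis for one-dimensional charge transfer models, arXiv:2505.00867.
\bibitem{CM2} G. Chen and A. Moutinho, Scattering theory and dispersive estimates for general 1d charge transfer models, arXiv:2510.11807.
\bibitem{CM3} G. Chen and A. Moutinho, Asymptotic stability of multi-solitons for 1d supercritical NLS, arXiv:2509.03637.
\bibitem{CG} M. Coles and S. Gustafson, A degenerate edge bifurcation in the 1D linearized nonlinear Schr\"odinger equation, \emph{Discrete Contin. Dyn. Syst.} 36 (2016).
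\bibitem{CuM1} S. Cuccagna and M. Maeda, The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$, arXiv:2404.14287.
\bibitem{CuM2} S. Cuccagna and M. Maeda, On the asymptotic stability of ground states of the pure power NLS on the line at 3rd and 4th order Fermi Golden Rule, arXiv:2405.11763.
\bibitem{CuM3} S. Cuccagna and M. Maeda, On the asymptotic stability on the line of ground states of the pure power NLS with $0\le2-p\ll1$, arXiv:2410.01546.
\bibitem{GW} Z. Gang and M. I. Weinstein, Equipartition of mass in nonlinear Schr\"odinger/Gross--Pitaevskii equations, \emph{Appl. Math. Res. Express} (2011).
\bibitem{Kim} T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.
\bibitem{KT} H. Koch and D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, \emph{Publ. Math. IH\'ES} 139 (2024).
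\bibitem{KM} M. Kowalczyk and Y. Martel, Kink dynamics under odd perturbations for $(1+1)$-scalar field models with one internal mode, arXiv:2203.04143.
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{KS} J. Krieger and W. Schlag, Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension, \emph{J. Amer. Math. Soc.} 19 (2006).
\bibitem{Ma1} Y. Martel, Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode, \emph{Probab. Math. Phys.} 3 (2022).
\bibitem{Ma2} Y. Martel, Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation, \emph{Invent. Math.} 237 (2024).
\bibitem{MM} Y. Martel and F. Merle, Multi solitary waves for nonlinear Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006), 849--864.
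\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations, \emph{Duke Math. J.} 133 (2006).
\bibitem{P1} G. Perelman, Some results on the scattering of weakly interacting solitons for nonlinear Schr\"odinger equations, in \emph{Spectral theory, microlocal analysis, singular manifolds}, Akademie Verlag, 1997.
\bibitem{P2} G. Perelman, Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 29 (2004).
\bibitem{RSS} I. Rodnianski, W. Schlag and A. Soffer, Asymptotic stability of $N$-soliton states of NLS, arXiv:math/0309114.
\bibitem{S} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, \emph{Comm. Math. Phys.} 153 (1993).
\bibitem{W} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, \emph{SIAM J. Math. Anal.} 16 (1985).
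\end{thebibliography}

\end{document}
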